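\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\def\rb{\mathbb{R}}
\def\cb{\mathbb{C}}
\def\eb{\mathbb{E}}
\def\ot{\otimes}
\def\ep{\varepsilon}
\def\vol{\mathrm{vol}}
\def\Vol{\mathrm{Vol}}
\def\Id{\mathrm{Id}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Gauss--Bonnet integrands under strong quarter pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.}
\textit{We prove Hopf's conjecture on the sign of the Euler characteristic, in every even dimension, for closed manifolds whose negative curvature is pointwise quarter pinched, provided the bound nearest to zero holds in the strong sense of Thorpe. The Gauss--Bonnet integrand itself has the expected sign. We also show that in high dimension it can have the wrong sign under any pinching below $1/10$.}
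\footnote{Key words: Hopf conjecture, Gauss--Bonnet integrand, curvature pinching, hyperbolic polynomials.\\ MSC: 53C20, 57R20, 26C10}

\section*{Introduction}

Throughout, $V$ is a Euclidean space of even dimension $n=2m$, with volume element $\vol\in\Lambda^nV$. A curvature operator is a symmetric endomorphism $R$ of $\Lambda^2V$ which satisfies the first Bianchi identity. Its sectional curvature on an orthonormal pair $(x,x')$ is $\langle R(x\wedge x'),x\wedge x'\rangle$, so that the identity $I$ is the curvature operator of the unit sphere. We regard $R$ as an element of $\Lambda^2V\ot\Lambda^2V$ and multiply by the wedge product in each factor. The Gauss--Bonnet integrand $P(R)$ is defined by
$$R^m=m!\,P(R)\,\vol\ot\vol .$$
For a closed Riemannian manifold $M$ of dimension $2m$, with curvature operator $R_M$, the Gauss--Bonnet--Chern theorem~\cite{ch44} reads
\begin{equation}\label{gbc}
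\chi(M)=(2\pi)^{-m}\int_MP(R_M).
\end{equation}
Hopf's conjecture predicts that $(-1)^m\chi(M)>0$ when the sectional curvature is negative. Since $P(-R)=(-1)^mP(R)$, one is led to ask which positively curved operators $R$ satisfy $P(R)>0$.

\bigskip
In dimension four all of them do, by an argument of Milnor recorded by Chern~\cite{ch55}. Geroch~\cite{ge} showed that this fails in dimension six (see also~\cite{kl}). The integrand is positive in every dimension when $R$ is a positive definite operator. This observation is attributed to Kostant (see~\cite{ku,bk}).

\bigskip
Several pinching criteria are known. Bourguignon and Karcher~\cite{bk} obtained the sign of the integrand under a pinching $1-O(1/n)$. Donnelly and Xavier~\cite{dx}, Jost and Xin~\cite{jx}, and Ballmann and Br\"uning~\cite{bb} obtained the sign of $\chi(M)$ from $L^2$ vanishing theorems, again under a pinching which tends to $1$ with the dimension. Gromov~\cite{gr91} settled the K\"ahler case.

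\bigskip
Here we reach the constant $1/4$ in all dimensions, at the price of using Thorpe's form of the lower curvature bound. A $4$-form $\eta$ defines a symmetric endomorphism of $\Lambda^2V$ by $\langle\eta(\alpha),\beta\rangle=\langle\eta,\alpha\wedge\beta\rangle$, and adding it to $R$ does not change the sectional curvature. For $0<a\leq b$, we call $R$ \textit{strongly $(a,b)$-pinched} if
\begin{itemize}
\item there is a $4$-form $\eta$ such that $R+\eta\geq aI$;
\item the sectional curvature of $R$ is at most $b$.
\end{itemize}
The first condition says that the sectional curvature minus $a$ is a sum of squares of $2$-forms. In dimension four it is equivalent to the sectional curvature being at least $a$~\cite{th}. In higher dimension it is more restrictive~\cite{zo}; see~\cite{bm} for a systematic study. No bound is imposed on $\eta$, and $R$ may have arbitrarily negative eigenvalues (section~\ref{sec:indef}).

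\bigskip
\textbf{Main theorem.}
\textit{If $R$ is strongly $(a,b)$-pinched with $b\leq 4a$, then
$$P(R)>0\qquad\text{and}\qquad P(R)\geq\Big(\frac{4a-b}{3}\Big)^mP(I).$$
Consequently, let $M$ be a closed Riemannian manifold of dimension $2m$ such that $-R_M$ is strongly $(a,4a)$-pinched at each point, for some $a>0$ which may depend on the point. Then $(-1)^m\chi(M)>0$.}

\bigskip
The proof has two steps. We first write $P(R)$ as a Gaussian average of a Pfaffian, which is a hyperbolic polynomial. We then show that part of this average is the flow of a wave operator, and that this flow keeps the roots real as long as they move no faster than the waves. That speed limit is the inequality $b\leq4a$. What is left is an average of even polynomials with real roots, whose sign is known.

\bigskip
We also show that pinching cannot be dispensed with, however large the dimension. For every $\delta<1/10$ and every large even $n$, there is a strongly $(\delta,1)$-pinched operator with $P(R)<0$ (theorem~\ref{theo:neg}). The best dimension-free constant for the sign of the integrand under strong pinching therefore lies between $1/10$ and $1/4$. We do not determine it. Nor do we prove Hopf's conjecture under quarter pinching of the sectional curvature alone, since the sum of squares is essential to our argument.

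\tableofcontents

\section{Gaussian averages of Pfaffians}
\label{sec:gauss}

Gaussian and Pfaffian expressions for the Euler form are classical (see~\cite{mq,at}). We derive the version that we need.

Fix an orthonormal basis $e_1,\dots,e_n$ of $V$. Consider the algebra
$$\mathcal D:=\bigoplus_{p+q\text{ even}}\Lambda^pV_\cb\ot\Lambda^qV_\cb,
\qquad(\alpha\ot\beta)(\alpha'\ot\beta')=(\alpha\wedge\alpha')\ot(\beta\wedge\beta').$$
It is commutative. We write $[\,\cdot\,]$ for the coefficient of $\vol\ot\vol$. An endomorphism $R$ of $\Lambda^2V$ is identified with $\sum_{i<j}R(e_i\wedge e_j)\ot(e_i\wedge e_j)$. Then $P(R)=[\exp R]$, and this makes sense without the Bianchi identity. For a matrix $X$ and a skew-symmetric matrix $B$, set
$$\widehat X:=\sum_{i,j}X_{ij}\,e_i\ot e_j,\qquad \omega_B:=\sum_{i<j}B_{ij}\,e_i\wedge e_j .$$
We have $\widehat X^2=2\Lambda^2X$ and $[\exp\widehat X]=\det X$. For $s\in\cb$, a real skew-symmetric $A$ and a complex skew-symmetric $B$, define
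$$\Phi(s,A,B):=\big[\exp\big(s\,\widehat\Id+\widehat A+\omega_B\ot1+1\ot\omega_{\overline B}\big)\big].$$

\begin{lemma}\label{lem:phi}
The function $\Phi$ is a homogeneous polynomial of degree $n$ in $(s,A,B,\overline B)$, monic of degree $n$ in $s$. It satisfies $\Phi(s,A,0)=\det(s+A)$ and $\Phi(s,A,-B)=\Phi(s,A,B)$. Moreover
\begin{equation}\label{square}
\Phi(s,A,B)^2=\det(s+\mathcal A),\qquad
\mathcal A:=\begin{pmatrix}A&B\\ \overline B&-A\end{pmatrix},
\end{equation}
and all the roots of $\Phi(\cdot,A,B)$ are purely imaginary.
\end{lemma}

\begin{proof}
Only the $n$-th power of the exponent contributes to bidegree $(n,n)$, and each contributing term has as many factors $\omega_B\ot1$ as factors $1\ot\omega_{\overline B}$. This gives the first assertions.

Take anticommuting variables $\xi_1,\dots,\xi_n,\zeta_1,\dots,\zeta_n$. The map
$$e_J\ot e_K\mapsto(-1)^{q(q-1)/2}\xi_J\zeta_K,\qquad q=|K|,$$
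is an algebra isomorphism from $\mathcal D$ onto the even part of their exterior algebra. With $X=s+A$, it sends the exponent to
$$\sum_{i,j}X_{ij}\xi_i\zeta_j+\sum_{i<j}\big(B_{ij}\xi_i\xi_j-\overline B_{ij}\zeta_i\zeta_j\big).$$
Up to sign, $\Phi$ is therefore the Pfaffian of this $2$-form. As $n$ is even,
$$\Phi^2=\det\begin{pmatrix}B&X\\-X^T&-\overline B\end{pmatrix}
=\det\begin{pmatrix}X&B\\ \overline B&X^T\end{pmatrix}=\det(s+\mathcal A).$$
Finally, $\mathcal A$ is skew-Hermitian.
\end{proof}

Given real skew-symmetric matrices $A_1,\dots,A_d$ and $y\in\rb^d$, we put $A(y):=\sum_\nu y_\nu A_\nu$.

\begin{prop}\label{prop:gauss}
Let $a\geq0$, let $A_\nu$ and $B_\mu$ be finitely many real skew-symmetric matrices, and let
\begin{equation}\label{form}
R=aI+\sum_\nu\Lambda^2A_\nu+2\sum_\mu\omega_{B_\mu}\ot\omega_{B_\mu}.
\end{equation}
Let $\sigma$, $y_\nu$, $\mathrm{Re}\,z_\mu$, $\mathrm{Im}\,z_\mu$ be independent standard real Gaussian variables, and set $B=\sum_\mu z_\mu B_\mu$. Then
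$$P(R)=\eb\,\Phi\big(\sqrt a\,\sigma,A(y),B\big).$$
\end{prop}

\begin{proof}
The element $G=\sqrt a\,\sigma\,\widehat\Id+\widehat{A(y)}+\omega_B\ot1+1\ot\omega_{\overline B}$ is a linear combination of independent standard Gaussian variables, with commuting nilpotent coefficients. Hence $\eb\exp G=\exp(\frac12\eb G^2)$. From $\eb z_\mu^2=0$ and $\eb|z_\mu|^2=2$ we get $\frac12\eb G^2=R$.
\end{proof}

In particular $P(I)=\eb\sigma^{2m}$.

\section{Strongly pinched operators}
\label{sec:curv}

For a real skew-symmetric matrix $A$, set
$$R_A:=\Lambda^2A+2\,\omega_A\ot\omega_A .$$
Its components are $A_{ik}A_{jl}-A_{il}A_{jk}+2A_{ij}A_{kl}$. Their cyclic sum over $(j,k,l)$ vanishes, so $R_A$ is a curvature operator. The difference $3\,\omega_A\ot\omega_A-R_A$ has components $A_{ij}A_{kl}+A_{ik}A_{lj}+A_{il}A_{jk}$, so it is a $4$-form. The sectional curvature of $R_A$ is thus $3\langle Ax,x'\rangle^2$. We write $\|\cdot\|$ for the operator norm.

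\begin{lemma}\label{lem:dec}
A curvature operator $R$ is strongly $(a,b)$-pinched if and only if
$$R=aI+\sum_{\nu=1}^dR_{A_\nu}\qquad\text{with}\qquad
\|A(y)\|^2\leq\frac{b-a}{3}\,|y|^2\quad\text{for all }y\in\rb^d.$$
\end{lemma}

\begin{proof}
If $R+\eta\geq aI$, the spectral theorem gives $R+\eta-aI=3\sum_\nu\omega_{A_\nu}\ot\omega_{A_\nu}$. The curvature operators $R$ and $aI+\sum R_{A_\nu}$ then have the same sectional curvature, so they are equal. Conversely, $\sum R_{A_\nu}$ differs from a nonnegative operator by a $4$-form.

The sectional curvature of $aI+\sum R_{A_\nu}$ on $(x,x')$ is
$$a+3\sum_\nu\langle A_\nu x,x'\rangle^2=a+3\max_{|y|=1}\langle A(y)x,x'\rangle^2.$$
Its maximum over orthonormal pairs is $a+3\max_{|y|=1}\|A(y)\|^2$.
\end{proof}

So a strongly pinched operator has the form~(\ref{form}), with $B_\nu=A_\nu$.

\section{A flow on hyperbolic polynomials}
\label{sec:flow}

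A real homogeneous polynomial $F$ of degree $n$ is \textit{hyperbolic} with respect to a vector $e$ if $F(e)\neq0$ and, for every real $x$, the roots of $\mu\mapsto F(x-\mu e)$ are real. These roots are called the eigenvalues of $x$. The polynomial is \textit{strictly hyperbolic} if they are simple whenever $x\notin\rb e$. We use two classical facts.
\begin{itemize}
\item (G\aa rding~\cite{ga}, see also~\cite{hl}.) If all the eigenvalues of $v$ are positive, then each ordered eigenvalue of $x+v$ is larger than the corresponding eigenvalue of $x$.
\item (Nuij~\cite{nu}.) Every hyperbolic polynomial is a limit of strictly hyperbolic polynomials of the same degree, with respect to the same vector.
\end{itemize}

Let $f(s,y)$ be a real polynomial on $\rb\times\rb^d$, of total degree $n$, in which $s^n$ has coefficient $1$. Let $F(s,y,w)=w^nf(s/w,y/w)$ be its homogenization. We say that $f$ is \textit{$L$-hyperbolic} if, for every $y\in\rb^d$,
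\begin{itemize}
\item the roots $\lambda_1(y)\leq\dots\leq\lambda_n(y)$ of $f(\cdot,y)$ are all real;
\item the roots of $F(\cdot,y,0)$ have modulus at most $L|y|$.
\end{itemize}
In that case $F$ is hyperbolic with respect to $e=(1,0,0)$. G\aa rding's theorem, applied to $x=(0,y_0,1)$ and $v=(s,y,0)$ with $s>L|y|$, gives $\lambda_j(y_0+y)<\lambda_j(y_0)+s$. Hence \textit{each $\lambda_j$ is $L$-Lipschitz}.

\bigskip
For $c\geq0$ consider the wave operator
$$D_c:=\frac12\Big(\Delta_y-c\,\frac{\partial^2}{\partial s^2}\Big).$$
Its exponential acts on polynomials by a finite sum and leaves their part of top degree unchanged. For $d=0$ this is the backward heat flow, which is well known to keep roots real (see~\cite{db}). Analogous results for products of half-planes are due to Lieb and Sokal~\cite{ls} and to Borcea and Br\"and\'en~\cite{bob}. We need a version in which the condition on $c$ does not depend on $d$. We first examine a collision of roots.

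\begin{lemma}\label{lem:coll}
Let $f$ be $L$-hyperbolic, and let $s_0$ be a root of $f(\cdot,y_0)$ of multiplicity $k\geq2$. The Taylor expansion of $f$ at $(s_0,y_0)$ starts with a nonzero multiple of a homogeneous polynomial
$$h(s,y)=s^k+h_1(y)s^{k-1}+h_2(y)s^{k-2}+\dots+h_k(y).$$
If $(e^{-tD_c}f)(\cdot,y_0)$ has only real roots for all small $t>0$, then the linear form $h_1$ satisfies
$$k^2c\leq|\nabla h_1|^2\leq k^2L^2 .$$
\end{lemma}

\begin{proof}
Translate $(s_0,y_0)$ to the origin. Exactly $k$ of the functions $\lambda_j$ vanish at $y=0$, and they are bounded by $L|y|$. Thus $f=O((|s|+|y|)^k)$, and
$$f^\ep(s,y):=\ep^{-k}f(\ep s,\ep y)\longrightarrow\kappa\,h(s,y)\qquad(\ep\to0)$$
with $\kappa\neq0$ and $h$ of the stated form. For fixed $y$, the polynomial $f^\ep(\cdot,y)$ has at least $k$ roots in $[-L|y|,L|y|]$. By Hurwitz's theorem, the $k$ roots $\mu_1,\dots,\mu_k$ of $h(\cdot,y)$ lie in that interval. This gives $|h_1(y)|\leq kL|y|$, which is the upper bound. It also gives
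$$2h_2(y)=h_1(y)^2-\sum_j\mu_j^2\leq\frac{k-1}{k}\,h_1(y)^2 .$$
Summing over an orthonormal basis of $\rb^d$, we find
\begin{equation}\label{newton}
\Delta h_2\leq\frac{k-1}{k}\,|\nabla h_1|^2 .
\end{equation}

On the other hand, $\ep^{-k}(e^{-\ep^2D_c}f)(\ep s,0)=(e^{-D_c}f^\ep)(s,0)$. By the hypothesis and Hurwitz's theorem, the polynomial
$$(e^{-D_c}h)(s,0)=s^k+\frac12\big(ck(k-1)-\Delta h_2\big)s^{k-2}+\cdots$$
has only real roots. Their sum is zero, so the sum of their squares is $\Delta h_2-ck(k-1)$. This number is nonnegative, and~(\ref{newton}) yields the lower bound.
\end{proof}

\begin{prop}\label{prop:flow}
If $f$ is $L$-hyperbolic and $c\geq L^2$, then $e^{tD_c}f$ is $L$-hyperbolic for all $t\geq0$.
\end{prop}

\begin{proof}
The part of top degree does not move, so we only have to show that the roots stay real. This conclusion is closed under limits of $f$ and $c$. We may therefore assume $c>L^2$. By Nuij's theorem we may also assume that $F$ is strictly hyperbolic. Indeed, a close enough approximation, normalized by $F(e)=1$, increases $L$ so little that $c>L^2$ still holds.

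Let $F_t$ be the homogenization of $f_t=e^{tD_c}f$. Strict hyperbolicity is an open condition, because it is checked on the compact sphere $|y|^2+w^2=1$. Suppose that it fails for some $t\geq0$, and let $t_0>0$ be the first such time. By continuity $f_{t_0}$ is $L$-hyperbolic. Some polynomial $F_{t_0}(\cdot,y,w)$ with $(y,w)\neq0$ has a multiple root. Here $w\neq0$, since $F_{t_0}(\cdot,y,0)=F(\cdot,y,0)$. So $f_{t_0}(\cdot,y/w)$ has a multiple root, while $f_t(\cdot,y/w)$ has real roots for $0\leq t<t_0$. Lemma~\ref{lem:coll} gives $c\leq L^2$, a contradiction.
\end{proof}

\section{On the sign of the integrand}
\label{sec:sign}

Let $R$ be of the form~(\ref{form}), and assume that $\|A(y)\|\leq L|y|$ with $L^2\leq a$ and $a>0$. For a fixed complex skew-symmetric matrix $B$, set
$$f_B(s,y):=(-1)^m\Phi(is,A(y),B).$$
By lemma~\ref{lem:phi}, this polynomial is monic in $s$ and has real roots for real $y$. In particular it is real. Its part of top degree is $f_0(s,y)=\det(s-iA(y))$, whose roots have modulus at most $L|y|$. Hence $f_B$ is $L$-hyperbolic, whatever the size of $B$. The same lemma gives
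\begin{equation}\label{even}
f_B(-s,-y)=f_{-B}(s,y)=f_B(s,y).
\end{equation}

Choose $c\in[L^2,a]$ and define
$$q_B(s):=(e^{D_c}f_B)(s,0)=\eb\,f_B\big(s+i\sqrt c\,\sigma',y\big),$$
where the average is over independent standard Gaussian variables $\sigma',y_1,\dots,y_d$. The polynomial $q_B$ is monic of degree $2m$. Its roots are real by proposition~\ref{prop:flow}, and it is even by~(\ref{even}). Thus
$$q_B(s)=\prod_{j=1}^m\big(s^2-\rho_j(B)^2\big),\qquad\rho_j(B)\in\rb .$$
In proposition~\ref{prop:gauss}, split the scalar Gaussian variable of variance $a$ into independent parts of variances $c$ and $a-c$. We obtain
\begin{equation}\label{product}
P(R)=(-1)^m\,\eb\,q_B\big(i\sqrt{a-c}\,\sigma\big)
=\eb\prod_{j=1}^m\big((a-c)\sigma^2+\rho_j(B)^2\big),
\end{equation}
where the average is now over $\sigma$ and $B$. This formula yields the following result.

\begin{theo}\label{theo:pos}
Let $R=aI+\sum_\nu\Lambda^2A_\nu+Q$, where $a>0$, the matrices $A_\nu$ are real and skew-symmetric, and $Q$ is a nonnegative symmetric operator on $\Lambda^2V$. If $\|A(y)\|\leq L|y|$ for all $y$ and $L^2\leq a$, then
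$$P(R)>0\qquad\text{and}\qquad P(R)\geq(a-L^2)^mP(I).$$
\end{theo}

\begin{proof}
By the spectral theorem applied to $Q$, the operator $R$ has the form~(\ref{form}). The second inequality follows from~(\ref{product}) with $c=L^2$.

For the first one, take $c=a$. Then $P(R)$ is the Gaussian average of the nonnegative polynomial $B\mapsto(-1)^mq_B(0)$. It is enough to show that $q_0(0)\neq0$. Otherwise $0$ is a root of the even polynomial $q_0$, of multiplicity $k\geq2$. By proposition~\ref{prop:flow}, lemma~\ref{lem:coll} applies to $e^{D_a}f_0$ at the origin, and it gives $k^2a\leq|\nabla h_1|^2$. But transposition shows that $f_0(s,-y)=f_0(s,y)$. So $e^{D_a}f_0$ is even in $y$, and $h_1=0$. This contradicts $a>0$.
\end{proof}

\begin{proof}[Proof of the main theorem]
By lemma~\ref{lem:dec}, a strongly $(a,b)$-pinched operator has the form required in theorem~\ref{theo:pos}, with $L^2=(b-a)/3$. The condition $L^2\leq a$ is $b\leq4a$, and $a-L^2=(4a-b)/3$. For the last assertion, the function $(-1)^mP(R_M)=P(-R_M)$ is positive everywhere, and we conclude by~(\ref{gbc}).
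\end{proof}

As $Q$ is arbitrary, both inequalities persist when a nonnegative curvature operator is added to $R$. In this form the result contains Kostant's criterion.

\section{Some examples}\subsection{On indefinite curvature operators}
\label{sec:indef}

If $J_1,\dots,J_d$ are anticommuting orthogonal complex structures on $V$, then $\|\sum y_\nu J_\nu\|=|y|$. Hence, for $u\geq0$,
$$R=I+u\sum_\nu R_{J_\nu}$$
is strongly $(1,1+3u)$-pinched. For $u=1$ and $d=1$ or $3$, the usual complex structures give the complex and quaternionic projective spaces. Their noncompact duals satisfy the hypothesis of the main theorem with no room to spare.

Now let $d$ be arbitrary. Choose a Euclidean space $W$ with $d$ anticommuting orthogonal complex structures $j_\nu$, and take $V=W\oplus W$ and $J_\nu=j_\nu\oplus(-j_\nu)$. The map $X(w,w')=(-w',w)$ anticommutes with each $J_\nu$, and $\omega_X$ is orthogonal to each $\omega_{J_\nu}$. Therefore
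$$R(\omega_X)=(1-ud)\,\omega_X .$$
So, as the dimension grows, strong pinching gives no lower bound on the curvature operator, even when $a/b$ is close to $1$.

\subsection{On negative integrands}

Let $n=2m\geq6$ and $u>3$. Write $m-3=N_1+N_2+N_3$, with integers $N_\nu\geq0$ which differ by at most $1$, and take
$$V=\rb^3\oplus\rb^3\oplus\cb^{N_1}\oplus\cb^{N_2}\oplus\cb^{N_3}.$$
For $\nu=1,2,3$, let $E_\nu$ be the $3\times3$ matrix whose entries are the Levi-Civita symbols $\ep_{\nu jk}$. Let $A_\nu$ be the real endomorphism which acts by $\sqrt u\,E_\nu$ on both copies of $\rb^3$, by $\sqrt u$ times the complex structure on $\cb^{N_\nu}$, and by $0$ on the other two summands. Then $\|A(y)\|=\sqrt u\,|y|$, so
$$R:=I+R_{A_1}+R_{A_2}+R_{A_3}$$
is strongly $(1,1+3u)$-pinched. For large $u$, its restriction to $\rb^3\oplus\rb^3$ is an example of the kind found by Geroch~\cite{ge}. The three complex summands serve to amplify its negative contribution.

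\begin{lemma}\label{lem:ex}
Let $\sigma$ be a standard Gaussian variable and $r_1,r_2,r_3$ chi-square variables with three degrees of freedom, all independent. Set $X_\nu=\sigma^2+ur_\nu$. Then
$$P(R)=\eb\Big[X_1^{N_1}X_2^{N_2}X_3^{N_3}
\Big(\sigma^2\big(\sigma^2+u(r_1+r_2+r_3)\big)^2-\frac89u^3r_1r_2r_3\Big)\Big].$$
\end{lemma}

\begin{proof}
Apply proposition~\ref{prop:gauss} with $B_\nu=A_\nu$. The matrix in~(\ref{square}) is
$$\mathcal A=\sum_\nu T_\nu\ot A_\nu,\qquad
T_\nu=\begin{pmatrix}y_\nu&z_\nu\\ \overline z_\nu&-y_\nu\end{pmatrix}=\sum_{j=1}^3\tau_{\nu j}\,p_j .$$
Here $p_1,p_2,p_3$ are the Pauli matrices, and $\tau$ is a $3\times3$ matrix of independent standard Gaussian variables. Put $r_\nu=\sum_j\tau_{\nu j}^2$, so that $T_\nu^2=r_\nu\Id$. Since $\Phi$ is the monic square root of $\det(s+\mathcal A)$,
$$\Phi=\det\Big(s+\sqrt u\sum_\nu T_\nu\ot E_\nu\Big)\prod_\nu(s^2+ur_\nu)^{N_\nu}.$$

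The first factor does not change when $\tau$ is multiplied on either side by an element of $SO(3)$, since this conjugates the matrix. To compute it we may assume $\tau=\mathrm{diag}(t_1,t_2,t_3)$. View $\sum t_\nu p_\nu\ot E_\nu$ as a $3\times3$ matrix of $2\times2$ blocks, and conjugate it by $\mathrm{diag}(p_1,p_2,p_3)$. For distinct $j,\nu,k$ we have $p_jp_\nu p_k=i\ep_{j\nu k}\Id$. The result is therefore the sum of two copies of
$$-i\begin{pmatrix}0&t_3&t_2\\t_3&0&t_1\\t_2&t_1&0\end{pmatrix}.$$
Hence the first factor equals
$$\big(s^3+us(r_1+r_2+r_3)+2iu^{3/2}\det\tau\big)^2 .$$
Given $r_1,r_2,r_3$, the rows of $\tau$ have independent uniform directions. So $\det\tau$ has conditional mean $0$ and conditional mean square $(3!/3^3)\,r_1r_2r_3$. The formula follows.
\end{proof}

\begin{theo}\label{theo:neg}
For every $\delta\in(0,1/10)$ and every sufficiently large even $n$, there is a strongly $(\delta,1)$-pinched curvature operator in dimension $n$ with $P(R)<0$. For $\delta=1/28$ there is one in every even dimension $n\geq6$.
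\end{theo}

\begin{proof}
The density of $r_\nu$ is proportional to $\sqrt r\,e^{-r/2}$. For fixed $\sigma$ and any integer $l\geq0$, the change of variable $r'=r+\sigma^2/u$ gives
\begin{equation}\label{shift}
\eb\big[X_\nu^l\,|\,\sigma\big]\leq e^{\sigma^2/2u}\,\eb\big[(ur_\nu)^l\big].
\end{equation}
Set $C=\prod_\nu\eb[(ur_\nu)^{N_\nu}]$ and $k_\nu=2N_\nu+3$, so that $k_1+k_2+k_3=n+3$. After weighting by $C^{-1}\prod(ur_\nu)^{N_\nu}$, the $r_\nu$ become independent chi-square variables with $k_\nu$ degrees of freedom.

In the positive term of lemma~\ref{lem:ex}, bound $\sigma^2+u\sum r_\nu$ by $\sum X_\nu$, expand the square and apply~(\ref{shift}). That term is at most
$$\eb\big[\sigma^2e^{3\sigma^2/2u}\big]\,Cu^2(n+3)(n+5)=\Big(1-\frac3u\Big)^{-3/2}Cu^2(n+3)(n+5).$$
In the negative term, use $X_\nu\geq ur_\nu$. Altogether,
\begin{equation}\label{bound}
P(R)\leq Cu^2\Big(\Big(1-\frac3u\Big)^{-3/2}(n+3)(n+5)-\frac89u\,k_1k_2k_3\Big).
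\end{equation}
Each $k_\nu$ is at least $(n-1)/3$. For fixed $u>3$, the right-hand side is thus negative when $n$ is large. Given $\delta<1/10$, define $u>3$ by $1+3u=1/\delta$ and take the operator $\delta R$.

For $\delta=1/28$ we have $u=9$ and $(1-3/u)^{-3/2}<2$. By~(\ref{bound}), it suffices that $(n+3)(n+5)\leq4k_1k_2k_3$. For $n=6,8,10$ this reads $99\leq108$, $143\leq180$ and $195\leq300$. For $n\geq12$ the smallest $k_\nu$, say $k$, is at least $5$, and $(n+3)(n+5)\leq(3k+4)(3k+6)\leq4k^3$.
\end{proof}

Every curvature operator is that of a Riemannian metric at a point. So, in high dimension, no pinching of negative sectional curvature below $1/10$ forces the integrand to have the sign $(-1)^m$.

\section{Some geometric consequences}

\subsection{On higher sectional curvatures}
The restriction of a strongly $(a,b)$-pinched curvature tensor to a subspace of $V$ is strongly $(a,b)$-pinched. If $b\leq4a$, the main theorem shows that the Gauss--Bonnet integrand is positive on every subspace of even dimension. Averaging over subspaces, all the Lipschitz--Killing curvatures of $R$ are positive.

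\subsection{On volumes}
Let $M$ be closed of dimension $2m$. Assume that $-R_M$ is everywhere strongly $(a,b)$-pinched, for constants $a,b$ with $b<4a$. The main theorem and~(\ref{gbc}), applied to $M$ and to the unit sphere, give
$$(-1)^m\chi(M)\geq2\,\Big(\frac{4a-b}{3}\Big)^m\frac{\Vol(M)}{\Vol(S^{2m})}.$$
Equality holds when $a=b$.

By a theorem of Gromov~\cite{gr78}, in each dimension $n\geq4$ only finitely many diffeomorphism types of closed manifolds carry a metric with sectional curvature in $[-1,0)$ and volume below a given bound. For fixed $m\geq2$ and fixed $b/a<4$, the manifolds above with a given Euler characteristic therefore fall into finitely many diffeomorphism types.

\end{document}
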